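\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[boxed,ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\conv}{conv}

\title{Optimal Coarse Approximation of Nonsymmetric Convex Bodies\\ by Polytopes and Semidefinite Lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

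\begin{document}
\maketitle

\begin{abstract}
How far can a convex body in $\R^n$ be, in the Banach--Mazur distance, from all polytopes with $N$ vertices? For centrally symmetric bodies the answer is $\sqrt{n/\log N}$ up to a logarithmic factor. For general bodies it was known to lie between the orders $\sqrt{n/\log(N/n)}$ and $n/\log(N/n)$, with stronger lower bounds only for a prescribed center of homothety.
We prove that the answer has order $n/\log N$ whenever $n+n^{3/4}\le N\le e^n$. The same holds for polytopes with $N$ facets and for bodies with a semidefinite lift of size $N$.
The upper bound gains a factor $\log n$ when $N$ is linear in $n$. It combines a frame whose coefficients are made nonnegative by an inward tilt with a small sample from a localized measure.
The lower bound allows every center and is attained by joins of bodies of dimension about $\log N$. For vertices and facets these bodies can be Euclidean balls.
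\end{abstract}

\section{Introduction}
\subsection{Problem Formulation}

For a convex body $K\subseteq\R^n$ and an affinely invariant class $\cP$ of convex bodies, consider
\begin{equation}\label{eq:P}\tag{P}
\delta(K,\cP):=\inf\bigl\{\lambda>1:\ K\subseteq Q\subseteq z+\lambda(K-z)\ \text{ for some } Q\in\cP,\ z\in\R^n\bigr\}.
\end{equation}
This is the Banach--Mazur distance from $K$ to $\cP$. Shrinking $Q$ about $z$ gives the equivalent inner form $z+\lambda^{-1}(K-z)\subseteq P\subseteq K$ with $P\in\cP$. In either form $z\in K$, because the contraction centered at $z$ maps $K$ into itself. Our object is the worst case
\[
\Delta_n(\cP):=\sup\{\delta(K,\cP): K\subseteq\R^n \text{ is a convex body}\}.
\]

\begin{example}[Polytopes]
We write $\cV_N$ for the polytopes with at most $N$ vertices, and $\cF_N$ for those with at most $N$ facets.
\end{example}

\begin{example}[Semidefinite lifts]\label{ex:lifts}
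A set $Q\subseteq\R^n$ has a \emph{semidefinite lift of size $N$} if
\[
Q=\{x:\ \text{there is an $N\times N$ matrix } Y\succeq0 \text{ with } (x,Y)\in\mathcal{A}\}
\]
for an affine subspace $\mathcal{A}$. We write $\cS_N$ for the convex bodies with such a lift. Taking $Y$ diagonal shows that $\cS_N$ contains $\cV_N$, $\cF_N$, and all projections of polytopes with $N$ facets. An affine section of $Q$ has a lift of the same size.
\end{example}

\begin{example}[Feasible steps]
Let $V\subseteq K-z$ be a finite set of feasible steps at $z$. Every feasible step is a nonnegative combination of $V$ with coefficient sum at most $\lambda$ exactly when $K-z\subseteq\lambda\conv(V\cup\{0\})$. Thus $\delta(K,\cV_N)$ is, up to one vertex, the best coefficient bound that $N$ search directions can have at any point of $K$.
\end{example}

John's theorem places every convex body within distance $n$ of a ball, and every symmetric body within distance $\sqrt n$. The question is whether this quadratic gap persists when the ball is replaced by a body of moderate complexity. The freedom to choose $z$ is the main difficulty for lower bounds, since a body can be very asymmetric about its barycenter and nearly symmetric about another point.

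Our approach has parallels with the treatment of curved constraints by Greenstein and Hallak \cite{GH}. Finitely many feasible directions cannot positively span a curved cone. They therefore ask only for the directions that keep a fixed angle from its boundary. They obtain these from a signed basis tilted toward an interior direction, which makes all coefficients nonnegative at a controlled cost.

Both parts of this idea have counterparts here. For the upper bound, a similar tilt converts a signed error that is small in each coordinate into a convex combination. A sample with far fewer than $n$ points then suffices, because its error can be absorbed. For the lower bound, we build a body in which every center lies near the apex of some circular cone. Any coarse approximation must then span the directions of that cone that keep a fixed angle from its boundary, and this takes many vertices.

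\paragraph{Outline.}
Section~\ref{sec:prelim} lists the classical tools. Sections~\ref{sec:frames} and~\ref{sec:measure} introduce tilted frames and the localized measure, and Section~\ref{sec:construction} combines them. Section~\ref{sec:analysis} proves the upper and lower bounds. Two auxiliary proofs are placed in the appendix.

\subsection{Contribution}

The main result, Theorem~\ref{thm:main}, is that for absolute constants $c,C>0$,
\[
c\,\frac{n}{\log N}\le\Delta_n(\cP)\le C\,\frac{n}{\log N}
\qquad\text{for } \cP\in\{\cV_N,\cF_N,\cS_N\},\quad n+n^{3/4}\le N\le e^n .
\]

\paragraph{A lower bound for every center.}
An explicit join of Euclidean balls is at distance at least $n/(30\log N)$ from all polytopes with $N$ vertices or $N$ facets (Theorem~\ref{thm:lower}). In particular, polynomially many vertices cannot guarantee distance $n^{1-\epsilon}$ for any $\epsilon>0$.

\paragraph{An upper bound for nearly simplicial polytopes.}
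Every convex body is within $O(n/\log n)$ of a polytope with at most $n+n^{3/4}$ vertices, and of one with at most $n+n^{3/4}$ facets (Theorem~\ref{thm:upper}). To our knowledge, no bound better than $O(n)$ was known for linearly many vertices or facets.

\paragraph{Lifts.}
In the worst case, linear and semidefinite lifts of size $N$ improve on polytopes with $N$ vertices by at most a constant factor (Theorem~\ref{thm:lifts}).

\subsection{Background}

\paragraph{Symmetric bodies.}
Barvinok \cite{Bar} showed that a symmetric body can be approximated with $N$ vertices within $\sqrt{n/\log N}$, up to a logarithmic factor. The Euclidean ball requires a ratio of order $\sqrt{n/\log(N/n)}$ for $N\ge2n$. We know of no larger earlier lower bound for $\Delta_n(\cV_N)$ in that range.

\paragraph{Upper bounds for general bodies.}
Szarek \cite{Sz} obtained the ratio $O(n/\log(N/n))$. Brazitikos, Chasapis and Hioni \cite{BCH} showed that $O(n)$ uniform random points give the ratio $O(n)$. Nasz\'odi \cite{Nas} derived such bounds from the $\varepsilon$-net theorem and an estimate for the volume of caps. These results already give our upper bound when $N\ge n^{1+\epsilon}$, with a constant depending on $\epsilon$. The factor $n$ in $N/n$ reflects the VC dimension of half-spaces, and the tilted frame is what removes it.

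\paragraph{Lower bounds for a prescribed center.}
The closest result is due to Huang and Rudelson \cite{HR}. For $Cn^2\le N\le e^{cn}$ they construct bodies that require a ratio of order $n/\log N$ when the homothety is centered at the barycenter. Since \eqref{eq:P} minimizes over the center, their theorem does not bound $\Delta_n$.

\paragraph{Lifts.}
Answering a question of Barvinok and Veomett \cite{BV}, Litvak, Rudelson and Tomczak-Jaegermann \cite{LRT} proved a lower bound of order $\sqrt{n/\log N}$ for projections of polytopes with $N$ facets. Counting arguments for semidefinite lifts appear in \cite{BDP}. Ours uses the method of Goldberg and Jerrum \cite{GJ}.

\paragraph{Techniques.}
Adding a positive dependence to a signed representation is classical, and it appears in quantitative Steinitz and Helly theorems \cite{AAK,IN}. Moving the center of polarity is used in \cite{IN,Iv}. Our cap estimate is a weighted version of the one behind \cite{Sz,Nas}. The sampling argument follows Mendelson's small-ball method \cite{Men}.

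\subsection{Notation}
The Euclidean norm and unit ball are $|\cdot|$ and $B$. A convex body is a compact convex set with nonempty interior. Its support function is $h_K$. When $0$ is an interior point, $\|\cdot\|_K$ is its gauge and $K^\circ$ its polar. Logarithms are natural, and $c,C,C_0,C_1,\dots$ denote positive absolute constants.

\section{Preliminaries}\label{sec:prelim}

A convex body is in \emph{L\"owner position} if $B$ is the ellipsoid of least volume containing it. The following five results are standard.

\begin{lemma}[John's theorem; see \cite{Ball}]\label{lem:john}
If $K$ is in L\"owner position, then $B/n\subseteq K$. Moreover, there are at most $n(n+3)/2$ unit vectors $u_j\in K$ and weights $c_j>0$ with
\[
\sum_j c_ju_j=0,\qquad \sum_j c_ju_ju_j^{T}=I,\qquad \sum_j c_j=n .
\]
\end{lemma}

\begin{lemma}[Sparsification \cite{BSS}]\label{lem:bss}
Let $A=\sum_k x_kx_k^T$ be positive definite on $\R^n$ and let $d>1$. There are weights $s_k\ge0$, at most $\lceil dn\rceil$ of them nonzero, with
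\[
A\preceq\sum_k s_kx_kx_k^T\preceq\kappa A,\qquad \kappa=\Bigl(\frac{\sqrt d+1}{\sqrt d-1}\Bigr)^2 .
\]
\end{lemma}

\begin{lemma}[Gr\"unbaum's inequality; see \cite{LV}]\label{lem:grunbaum}
Under a log-concave probability density, every closed half-space containing the mean has probability at least $1/e$.
\end{lemma}

\begin{lemma}[Spherical caps; see \cite{Ball}]\label{lem:cap}
For a unit vector $u\in\R^m$ and $0\le s<1$, the cap $\{\theta\in S^{m-1}:\ip{\theta}{u}\ge s\}$ has normalized measure at most $e^{-ms^2/2}$.
\end{lemma}

\begin{lemma}[Symmetrization and contraction \cite{LT}]\label{lem:contraction}
Let $Z_1,\dots,Z_R$ be bounded i.i.d.\ random vectors, let $U\subseteq\R^n$ be compact, and let $\psi$ be $2$-Lipschitz with $\psi(0)=0$. With independent uniform signs $\epsilon_i$,
\[
\E\sup_{u\in U}\Bigl|\frac1R\sum_{i}\psi(\ip{u}{Z_i})-\E\psi(\ip{u}{Z_1})\Bigr|
\le 8\,\E\sup_{u\in U}\Bigl|\Bigl\langle u,\frac1R\sum_i\epsilon_iZ_i\Bigr\rangle\Bigr| .
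\]
\end{lemma}

\section{Tilted Frames}\label{sec:frames}

We first isolate the form of the inward tilt that we need.

\begin{definition}[Tilted frame]
A \emph{tilted frame} in $K$ consists of points $v_0,\dots,v_p\in K$, vectors $b_1,\dots,b_p\in\R^n$ and a weight $W>0$ such that
\[
y=\sum_{k=1}^p\ip{b_k}{y}\,v_k\quad\text{for all } y\in\R^n,\qquad v_1+\dots+v_p+Wv_0=0 .
\]
\end{definition}

\begin{lemma}[Tilting]\label{lem:tilt}
For a tilted frame, $P_0:=\conv\{v_0,\dots,v_p\}$ contains $0$ in its interior, and
\[
\|y\|_{P_0}\le(2p+W)\max_k|\ip{b_k}{y}|\qquad\text{for all } y\in\R^n .
\]
\end{lemma}
\begin{proof}
The second identity in the definition gives $0\in P_0$. Put $\eta=\max_k|\ip{b_k}{y}|$. Adding $\eta$ times the second identity to the first gives
\[
y=\sum_{k=1}^p\bigl(\ip{b_k}{y}+\eta\bigr)v_k+W\eta\,v_0 .
\]
The coefficients are nonnegative and their sum is at most $(2p+W)\eta$.
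\end{proof}

The next proposition provides a frame with barely more than $n$ points.

\begin{proposition}[Existence of a small frame]\label{prop:frame}
Let $n\ge3$ and let $K\subseteq\R^n$ be in L\"owner position. Then $K$ contains a tilted frame with
\[
p\le n+n^{2/3}+1,\qquad 2p+W\le Cn\log n,\qquad \max_k|b_k|\le12\,n^{1/3}.
\]
\end{proposition}
\begin{proof}
Take $u_j,c_j$ from Lemma~\ref{lem:john}; there are at most $n^2$ of them. Let $M=\lceil C_0n\log n\rceil$ and draw $y_1,\dots,y_M$ independently, each equal to $u_j$ with probability $c_j/n$. Set
\[
A=\frac nM\sum_k y_ky_k^T,\qquad \bar y=\frac1M\sum_k y_k .
\]
The summands of $A$ have norm $n/M$ and $\E A=I$. By the matrix Chernoff inequality \cite{Tr}, the bounds $I/2\preceq A\preceq2I$ fail with probability at most $2ne^{-M/(8n)}$.

For fixed $j$, the variable $n\ip{\bar y}{u_j}$ is a sum of independent centered terms bounded by $n/M$, with total variance $n/M$. By Bernstein's inequality it exceeds $1$ with probability at most $e^{-3M/(8n)}$. For $C_0$ large we may therefore fix a sample with $I/2\preceq A\preceq2I$ and $n\ip{\bar y}{u_j}\le1$ for all $j$. Then
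\begin{equation}\label{eq:ybar}
-\bar y=\sum_j\frac{c_j}{n}\bigl(1-n\ip{\bar y}{u_j}\bigr)u_j\in K,
\end{equation}
since the coefficients are nonnegative and sum to one.

Apply Lemma~\ref{lem:bss} to $A$ with $d=1+n^{-1/3}$, for which $\sqrt\kappa=(\sqrt d+1)^2/(d-1)\le6n^{1/3}$. We obtain a set $T$ of $p\le n+n^{2/3}+1$ indices and weights $\sigma_k>0$ with
\[
I/2\preceq\sum_{k\in T}\sigma_ky_ky_k^T\preceq2\kappa I .
\]
As $|y_k|=1$, each $\sigma_k$ is at most $2\kappa$. Hence $G:=\sum_{k\in T}y_ky_k^T\succeq I/(4\kappa)$.

Let $v_1,\dots,v_p$ list the points $y_k$, $k\in T$, and put $b_k=G^{-1}v_k$. These satisfy the first frame identity, and
\[
|b_k|^2\le\|G^{-1}\|\;v_k^TG^{-1}v_k\le4\kappa .
\]
Finally, set $W=2M$ and
\[
v_0=-\frac1{2M}\sum_{k\in T}y_k=\frac1{2M}\Bigl(\sum_{k\notin T}y_k+M(-\bar y)\Bigr).
\]
By \eqref{eq:ybar} and $0\in K$, we have $v_0\in K$. Also $2p+W\le4M$.
\end{proof}

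\section{The Localized Measure}\label{sec:measure}

The frame absorbs only errors with small coordinates, and uniform points of $K$ can fluctuate too much for that. We replace the uniform measure by one that is concentrated at scale $\sqrt{t/n}$ in every direction, yet still charges every cap cut off at a fraction $t$ of the way to the boundary.

\begin{definition}[Localized measure and center]\label{def:measure}
Let $K$ be in L\"owner position, let $t\in(0,1/2]$, and put $\beta=n/t$. Let $w$ maximize
\[
\varphi(y):=\int_K e^{-\beta|x-y|^2/2}\,dx,\qquad y\in\R^n .
\]
The \emph{localized measure} $\mu$ is the probability measure on $K$ with density proportional to $e^{-\beta|x-w|^2/2}$. The \emph{center} of $K$ is
\[
z_t(K):=\frac{2-t}{4-t}\,w .
\]
For other convex bodies, these objects are transported from L\"owner position by an affine map.
\end{definition}

\begin{lemma}[Properties of the center]\label{lem:center}
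The maximizer $w$ is unique, is the mean of $\mu$, and lies in the interior of $K$. The point $a=z_t(K)$ depends continuously on $K$ in the Hausdorff metric, and $K-a\subseteq-4n(K-a)$.
\end{lemma}

The proof is given in Appendix~\ref{app}. The next lemma contains the two estimates on which the sampling rests.

\begin{lemma}[Concentration and caps]\label{lem:measure}
Let $K$ be in L\"owner position and let $X\sim\mu$. For every $u\in\R^n$:
\begin{enumerate}
\item $\E\, e^{\ip{u}{X-w}}\le e^{|u|^2/(2\beta)}$.
\item $\mathbb{P}\bigl(\ip{u}{X-w}\ge t\,h_{K-w}(u)\bigr)\ge e^{-2-6nt}$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textit{Part 1.} Completing the square gives
\[
\E\, e^{\ip{u}{X-w}}=e^{|u|^2/(2\beta)}\,\frac{\varphi(w+u/\beta)}{\varphi(w)},
\]
and the last ratio is at most one by the choice of $w$.

\textit{Part 2.} Choose $x\in K$ with $\ip{u}{x-w}=h_{K-w}(u)$, and put $d=x-w$, so $|d|\le2$. Let $\nu$ be the law of $Y=(1-t)X+tx\in K$. A change of variables gives
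\[
\frac{d\nu}{d\mu}(Y)=(1-t)^{-n}\exp\Bigl(\frac\beta2\bigl(|Y-w|^2-|X-w|^2\bigr)\Bigr).
\]
Since $Y-w=(1-t)(X-w)+td$,
\[
|Y-w|^2-|X-w|^2\le2t(1-t)\ip{d}{X-w}+t^2|d|^2 .
\]
Part 1 and the bound $(1-t)^{-n}\le e^{2nt}$ now yield
\[
\int\Bigl(\frac{d\nu}{d\mu}\Bigr)^2d\mu=\E\,\frac{d\nu}{d\mu}(Y)\le e^{2nt}\,e^{\beta t^2|d|^2}\le e^{6nt}.
\]
Let $H=\{y:\ip{u}{y-w}\ge t\,h_{K-w}(u)\}$. Then $Y\in H$ whenever $\ip{u}{X-w}\ge0$, so $\nu(H)\ge1/e$ by Lemma~\ref{lem:grunbaum}. The Cauchy--Schwarz inequality gives $\nu(H)^2\le e^{6nt}\mu(H)$, as required.
\end{proof}

\section{The Tilted Sampling Construction}\label{sec:construction}

Algorithm~\ref{alg} adds a sample from $\mu$ to the tilted frame. Directions in which the frame is already wide need no further vertices. By Lemma~\ref{lem:tilt}, the remaining directions lie in a set with only $2p$ generators, so a small sample handles all of them at once.

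\begin{algorithm}[h]
\caption{Tilted Sampling}\label{alg}
\KwIn{a convex body $K\subseteq\R^n$ in L\"owner position, $t\in(0,1/2]$}
Take a tilted frame from Proposition~\ref{prop:frame} and set $P_0=\conv\{v_0,\dots,v_p\}$\;
Form $w$ and $\mu$ as in Definition~\ref{def:measure}\;
Draw $R=\lceil C_1n^{2/3}(\log n)^3e^{13nt}\rceil$ independent points $X_1,\dots,X_R\sim\mu$\;
Set $P_1=\conv\{w,X_1,\dots,X_R\}$\;
\Return{$P=\conv(P_0\cup P_1)$}
\end{algorithm}

\begin{theorem}[Approximation about the center]\label{thm:construction}
Let $n\ge3$, $t\in(0,1/2]$, and let $K\subseteq\R^n$ be a convex body with $a=z_t(K)$. There is a polytope $P$ with at most $n+C_2n^{2/3}(\log n)^3e^{13nt}$ vertices such that
\[
a+\frac t4(K-a)\subseteq P\subseteq K .
\]
\end{theorem}
\begin{proof}
We may assume that $K$ is in L\"owner position. The output of Algorithm~\ref{alg} lies in $K$ and has at most $p+R+2$ vertices, which is within the stated bound. We show that it satisfies the first inclusion with positive probability.

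\textbf{Step 1: a uniform estimate.}
Let $U=\{u:h_{P_0}(u)\le1/2\}$, a compact set, and put
\[
Z_i=X_i-w,\qquad S=\frac1R\sum_i\epsilon_iZ_i,\qquad \psi(s)=\min\{1,\max\{0,2s-1\}\}.
\]
By Lemma~\ref{lem:tilt},
\[
\sup_{u\in U}|\ip{u}{S}|=\tfrac12\max\{\|S\|_{P_0},\|-S\|_{P_0}\}\le\tfrac12(2p+W)\max_k|\ip{b_k}{S}| .
\]
Lemma~\ref{lem:measure}(1) gives $\E\, e^{s\ip{b_k}{S}}\le e^{s^2|b_k|^2/(2\beta R)}$ for all real $s$. The usual maximal inequality for subgaussian variables then shows that
\[
\E\max_k|\ip{b_k}{S}|\le12\,n^{1/3}\sqrt{\frac{2\log(2p)}{\beta R}} .
\]
Using $2p+W\le Cn\log n$, $\beta=n/t$ and Lemma~\ref{lem:contraction}, we obtain
\[
\E\sup_{u\in U}\Bigl|\frac1R\sum_i\psi(\ip{u}{Z_i})-\E\psi(\ip{u}{Z_1})\Bigr|
\le C\,n^{1/3}(\log n)^{3/2}\sqrt{\frac{nt}{R}} .
\]
Since $nt\le e^{nt}$, the right-hand side is smaller than $e^{-2-6nt}$ when $C_1$ is large enough. Fix a sample for which the supremum is smaller than $e^{-2-6nt}$.

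\textbf{Step 2: comparison of support functions.}
We claim that
\begin{equation}\label{eq:support}
h_{P_0}(u)+h_{P_1-w}(u)\ge\frac t2\,h_{K-w}(u)\qquad\text{for all } u .
\end{equation}
Both terms on the left are nonnegative. As $w$ is an interior point, we may normalize $u\ne0$ so that $t\,h_{K-w}(u)=1$. If $u\notin U$, the first term exceeds $1/2$.

If $u\in U$, Lemma~\ref{lem:measure}(2) gives $\E\psi(\ip{u}{Z_1})\ge e^{-2-6nt}$. By Step 1, $\psi(\ip{u}{Z_i})>0$ for some $i$. Thus $\ip{u}{X_i-w}>1/2$, and the second term exceeds $1/2$. This proves \eqref{eq:support}.

\textbf{Step 3: the inclusion.}
By \eqref{eq:support}, $P_0+P_1\supseteq w+\frac t2(K-w)$. Therefore
\[
P\supseteq\tfrac12(P_0+P_1)\supseteq\frac w2+\frac t4(K-w)=a+\frac t4(K-a),
\]
where the last equality uses $a=\frac{2-t}{4-t}w$.
\end{proof}

\section{Analysis}\label{sec:analysis}

\subsection{The upper bound}

For vertices it remains to choose $t$. For facets we pass to the polar body, which requires its center to be the origin. The continuity of $z_t$ lets us arrange this.

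\begin{lemma}[Centering the polar]\label{lem:polar}
For every convex body $K$ and $t\in(0,1/2]$, there is an interior point $y$ of $K$ with $z_t\bigl((K-y)^\circ\bigr)=0$.
\end{lemma}
\begin{proof}
Translate $K$ so that $0$ is an interior point. For $y$ in the interior put $L_y=(K-y)^\circ$ and $a(y)=z_t(L_y)$. By Lemma~\ref{lem:center}, $a$ is continuous.

Fix $\rho\in(0,1)$ with $\rho/(1-\rho)>4n$, and suppose that $\|y\|_K=\rho$. Since $h_{L_y}=\|\cdot\|_{K-y}$, we have $h_{L_y}(y)=\rho/(1-\rho)$ and $h_{L_y}(-y)\le1$. The inclusion in Lemma~\ref{lem:center} gives
\[
\frac{\rho}{1-\rho}-\ip{a(y)}{y}\le4n\bigl(1+\ip{a(y)}{y}\bigr).
\]
Hence $\ip{a(y)}{y}>0$ on the boundary of $\rho K$.

Let $\Pi$ be the Euclidean projection onto $\rho K$. By Brouwer's theorem, $y=\Pi(y-a(y))$ for some $y\in\rho K$. If $a(y)\ne0$, then $y$ is a boundary point of $\rho K$ with outer normal $-a(y)$. As $0\in\rho K$, this implies $\ip{a(y)}{y}\le0$, a contradiction.
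\end{proof}

\begin{theorem}[Upper bound]\label{thm:upper}
Let $n\ge2$ and $n+n^{3/4}\le N\le e^n$. For every convex body $K\subseteq\R^n$, both $\delta(K,\cV_N)$ and $\delta(K,\cF_N)$ are at most $Cn/\log N$.
\end{theorem}
\begin{proof}
Set $t=\log N/(195n)$, so that $t\le1/2$ and $e^{13nt}=N^{1/15}$. Considering $N\le2n$ and $N>2n$ separately shows that $N-n\ge(N/2)^{3/4}$. Since $\frac23+\frac1{15}<\frac34$, there is an absolute $n_0\ge3$ such that for $n\ge n_0$,
\[
C_2n^{2/3}(\log n)^3e^{13nt}\le C_2N^{11/15}(\log N)^3\le N-n .
\]
Theorem~\ref{thm:construction} now gives $\delta(K,\cV_N)\le\lambda:=4/t=780\,n/\log N$.

For facets, take $y$ from Lemma~\ref{lem:polar} and apply Theorem~\ref{thm:construction} to $L=(K-y)^\circ$. We get $P\in\cV_N$ with $L/\lambda\subseteq P\subseteq L$. Then $P^\circ\in\cF_N$ and $K-y\subseteq P^\circ\subseteq\lambda(K-y)$.

For $n<n_0$, put $K$ in L\"owner position. A regular simplex inscribed in $B/n$ contains $B/n^2$, so both distances are at most $n_0^2$. As $n/\log N\ge1$, enlarging $C$ covers this case.
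\end{proof}

\subsection{Joins and the lower bound}

\begin{definition}[Join]
Let $K_\ell\subseteq\R^{m_\ell}$, $\ell=1,\dots,q$, be origin-symmetric convex bodies. Their \emph{join} is
\[
J=\Bigl\{(x_\ell,\tau_\ell)_{\ell=1}^q:\ \tau_\ell\ge0,\ \ \sum_\ell\tau_\ell=1,\ \ x_\ell\in\tau_\ell K_\ell\Bigr\}.
\]
It is a convex body in the hyperplane $\sum_\ell\tau_\ell=1$, of dimension $\sum_\ell(m_\ell+1)-1$. We identify $\R^{m_\ell}$ with the flat $F_\ell$ on which $\tau_\ell=1$ and all other blocks vanish, so that $J\cap F_\ell=K_\ell$.
\end{definition}

Every point of $J$ has a block with $\tau_\ell\le1/q$. In that block the point is close to the apex of the cone over $K_\ell$. Consequently, even a large dilation about it changes $K_\ell$ only slightly.

\begin{lemma}[From coarse to fine approximation]\label{lem:join}
Suppose that $J\subseteq Q\subseteq z+\lambda(J-z)$ with $1<\lambda\le1+q/2$. Then $K_\ell\subseteq Q\cap F_\ell\subseteq2K_\ell$ for some $\ell$.
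\end{lemma}
\begin{proof}
Write $z=(\zeta_\ell,\sigma_\ell)_\ell\in J$ and choose $\ell$ with $\sigma_\ell\le1/q$. The first inclusion is immediate. If $y\in Q\cap F_\ell$ corresponds to $x\in\R^{m_\ell}$, then $z+(y-z)/\lambda\in J$. Reading off block $\ell$ gives
\[
x+(\lambda-1)\zeta_\ell\in\bigl(1+(\lambda-1)\sigma_\ell\bigr)K_\ell .
\]
Since $-\zeta_\ell\in\sigma_\ell K_\ell$, it follows that $x\in\bigl(1+2(\lambda-1)\sigma_\ell\bigr)K_\ell\subseteq2K_\ell$.
\end{proof}

\begin{theorem}[Explicit lower bound]\label{thm:lower}
For $n\ge2$ and $N\ge n+1$, there is a join $J$ of Euclidean balls, of dimension $n$, with
\[
\min\{\delta(J,\cV_N),\ \delta(J,\cF_N)\}\ge\frac{n}{30\log N}.
\]
\end{theorem}
\begin{proof}
Let $m=\lfloor8\log N\rfloor+1$ and $q=\lfloor(n+1)/(m+1)\rfloor$. Since $m+1\le10\log N$,
\[
1+\frac q3\ge\frac{q+1}{3}\ge\frac{n}{30\log N}.
\]
If $q=0$, the claim is trivial. Otherwise choose $m_\ell\ge m$ with $\sum_{\ell\le q}(m_\ell+1)=n+1$, and let $K_\ell$ be the unit ball of $\R^{m_\ell}$. As $N<e^{m/8}$, Lemma~\ref{lem:cap} shows that $N$ caps $\{\theta:\ip{\theta}{u}\ge1/2\}$ cannot cover $S^{m_\ell-1}$. We derive such a covering from any approximation with $1<\lambda<1+q/3$.

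\textbf{Facets.} Let $Q\in\cF_N$ satisfy $J\subseteq Q\subseteq z+\lambda(J-z)$. By Lemma~\ref{lem:join}, some section $Q\cap F_\ell$ lies between $B$ and $2B$. It is defined by at most $N$ inequalities $\ip{x}{u_i}\le h_i$ with $|u_i|=1$ and $h_i\ge1$. For a unit vector $\theta$, the point $2\theta$ is not interior to this section. Hence $\ip{\theta}{u_i}\ge1/2$ for some $i$, and the caps cover.

\textbf{Vertices.} Let $P\in\cV_N$ satisfy $z+\lambda^{-1}(J-z)\subseteq P\subseteq J$. Write $z=(\zeta_\ell,\sigma_\ell)_\ell$ and choose $\ell$ with $\sigma_\ell\le1/q$. For each unit $\theta\in\R^{m_\ell}$, the polytope $P$ contains a point whose block $\ell$ is
\[
(x_\ell,\tau_\ell)=\lambda^{-1}\bigl(\theta+(\lambda-1)\zeta_\ell,\ 1+(\lambda-1)\sigma_\ell\bigr).
\]
Using $|\zeta_\ell|\le\sigma_\ell$, at this point we have
\[
\lambda\Bigl(\ip{x_\ell}{\theta}-\frac{\tau_\ell}{2}\Bigr)\ge\frac12-\frac32(\lambda-1)\sigma_\ell>0 .
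\]
The same linear function is therefore positive at some vertex $v$ of $P$. Since $v\in J$,
\[
\ip{x_\ell(v)}{\theta}>\tau_\ell(v)/2\ge|x_\ell(v)|/2 .
\]
So the caps centered at the directions of the nonzero vectors $x_\ell(v)$ cover $S^{m_\ell-1}$.
\end{proof}

\begin{remark}[Directions away from the boundary]
In the second case, the vectors $(x_\ell(v),\tau_\ell(v))$ are feasible directions at the apex of the cone $\{|x|\le\tau\}$. The proof shows that their positive span must reach a fixed fraction of the way to the boundary in every direction. A polytope that approximates $J$ within $q/3$ thus solves a spanning problem of the kind posed in \cite{GH}, at a constant angle, in dimension $m_\ell$.
\end{remark}

\subsection{Semidefinite lifts}

Balls have small semidefinite lifts, so here we need other blocks. They are supplied by a counting bound, proved in Appendix~\ref{app}.

\begin{lemma}[Counting lifts]\label{lem:vc}
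Let $y_1,\dots,y_M\in\R^m$. Suppose that every subset of these points is cut out by some set with a semidefinite lift of size $N$. Then $M\le(m+N)^{C_3}$.
\end{lemma}

\begin{theorem}[Lower bound for lifts]\label{thm:lifts}
For $n\ge2$ and $N\ge n+1$, there is a convex body $J\subseteq\R^n$ with $\delta(J,\cS_N)\ge cn/\log N$.
\end{theorem}
\begin{proof}
Choose $C_4$ so large that $M:=\lfloor e^{m/64}\rfloor>(m+N)^{C_3}$ for all integers $m\ge C_4\log N$. Fix such an $m$. By Lemma~\ref{lem:cap} and a union bound, there are unit vectors $y_1,\dots,y_M\in\R^m$ with $|\ip{y_i}{y_j}|\le1/4$ for $i\ne j$. For $T\subseteq\{1,\dots,M\}$, put
\[
K_T=\conv\bigl(\tfrac14B\cup\{\pm y_i:i\in T\}\bigr).
\]
If $K_T\subseteq Q'\subseteq2K_T$, then $y_i\in Q'$ exactly when $i\in T$, because $h_{2K_T}(y_i)\le1/2$ for $i\notin T$. By Lemma~\ref{lem:vc}, there is a $T$ for which no such $Q'$ has a lift of size $N$. Call this body $K^{(m)}$.

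Now let $m=\lceil C_4\log N\rceil$ and $q=\lfloor(n+1)/(m+1)\rfloor$. The case $q=0$ is again trivial. Otherwise choose $m_\ell\ge m$ with $\sum_{\ell\le q}(m_\ell+1)=n+1$, and let $J$ be the join of the bodies $K^{(m_\ell)}$. Sections preserve the size of a lift, so Lemma~\ref{lem:join} gives
\[
\delta(J,\cS_N)\ge1+\frac q2\ge\frac{n+1}{2(m+1)}\ge\frac{cn}{\log N}. \qedhere
\]
\end{proof}

Since $\cV_N\cup\cF_N\subseteq\cS_N$, Theorems~\ref{thm:upper}, \ref{thm:lower} and~\ref{thm:lifts} combine to give the main result.

\begin{theorem}[Optimal coarse approximation]\label{thm:main}
There are absolute constants $c,C>0$ such that, for $n\ge2$, $n+n^{3/4}\le N\le e^n$, and each $\cP\in\{\cV_N,\cF_N,\cS_N\}$,
\[
c\,\frac n{\log N}\le\Delta_n(\cP)\le C\,\frac n{\log N}.
\]
\end{theorem}

\begin{remark}[Scope]
For $n+1<N<n+n^{3/4}$ the lower bounds remain valid, but we have not determined the order of $\Delta_n$. The vertices in Theorem~\ref{thm:construction} need not be extreme points of $K$, so the upper bound is not a Helly-type selection theorem. The body in Theorem~\ref{thm:lifts} is not explicit.
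\end{remark}

\section{Conclusion}
The largest Banach--Mazur distance from an $n$-dimensional convex body to the polytopes with $N$ vertices has order $n/\log N$, from $N=n+n^{3/4}$ up to $N=e^n$. Facets and semidefinite lifts give the same order. Hence the quadratic gap between symmetric and general bodies in John's theorem persists, up to a logarithmic factor, for descriptions of size $N$, whatever center is chosen. The order of the distance for polytopes with fewer than $n+n^{3/4}$ vertices remains open.

\appendix
\section{Proofs of the Auxiliary Lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:center}]
Work in L\"owner position. The function $\varphi$ is positive, real analytic, and tends to zero at infinity, so it attains its maximum. It is log-concave by Pr\'ekopa's theorem, so its maximizers form a convex set. If this set contained a segment, $\varphi$ would be constant on a line, which is impossible. Thus $w$ is unique. The equation $\nabla\varphi(w)=0$ says that $w$ is the mean of $\mu$, and hence $w$ is an interior point of $K$.

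Two affine maps that put a body in L\"owner position differ by an orthogonal map. By uniqueness, Definition~\ref{def:measure} does not depend on which one is used.

Suppose that $K_i\to K$. The L\"owner ellipsoids converge, by compactness and their uniqueness. The corresponding functions $\varphi_i$, each defined with the norm of its own ellipsoid, then converge to $\varphi$ locally uniformly. Their maximizers $w_i\in K_i$ are bounded, and every limit point maximizes $\varphi$. Therefore $w_i\to w$ and $z_t(K_i)\to z_t(K)$.

Finally, $a=\theta w$ with $0<\theta<1/2$. Since $w\in K$ and $B/n\subseteq K$, convexity gives $a+B/(2n)\subseteq K$. Hence $K-a\subseteq2B\subseteq-4n(K-a)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:vc}]
We use two standard facts from real algebraic geometry \cite{BPR}, as in \cite{GJ}.
\begin{enumerate}
\item[(i)] Consider a formula $\exists Z\,[f(Z,\xi)=0]$, where $f$ has degree at most $6$ and at most $r\ge2$ variables. It is equivalent to a Boolean combination of sign conditions on at most $2^{r^{C}}$ polynomials in $\xi$, each of degree at most $2^{r^{C}}$.
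\item[(ii)] Any $s$ polynomials of degree at most $d$ in $r$ variables realize at most $(Csd)^r$ sign patterns.
\end{enumerate}
The subspace $\mathcal{A}$ in Example~\ref{ex:lifts} is defined by at most $m+N^2$ affine equations in $(x,Y)$. Let $\alpha$ be the vector of their coefficients. Substitute $Y=ZZ^T$ and add the squares of the equations. Membership of $x$ in the lifted set becomes $\exists Z\,[f(Z,x,\alpha)=0]$, where $f$ is one fixed polynomial of degree $6$ in $r\le(m+N)^{C}$ variables.

Apply (i) with $\xi=(x,\alpha)$ and substitute $x=y_1,\dots,y_M$. The subset that is cut out is determined by the signs of at most $M2^{r^C}$ polynomials in $\alpha$, of degree at most $2^{r^C}$. If every subset occurs, (ii) gives
\[
2^M\le\bigl(CM\,4^{r^{C}}\bigr)^{r}.
\]
Taking logarithms shows that $M$ is bounded by a fixed power of $r$, and hence of $m+N$.
\end{proof}

\end{document}
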